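# Nash equilibria need not converge to the unique mean field equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth mean field game, with quadratic Hamiltonian and nondegenerate independent noises, that has exactly one solution for every initial distribution. Its exact $N$-player Nash equilibria, open-loop or closed-loop, stay away from this solution with probability tending to one. The example is stable under perturbation of the costs. We also disprove the closed-loop form of the conjecture that Nash equilibria of a potential game select the minimizer of the potential. Both results follow from a dimension reduction for the $N$-player system that remains valid after shocks form. It yields an explicit selection rule, in which the closed-loop Rankine–Hugoniot condition depends on a part of the cost that has no effect on the mean field equilibria.

## 1. Introduction

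### 1.1 The problem

Let $\mathbb X$ be $\mathbb R$ or $\mathbb T=\mathbb R/2\pi\mathbb Z$. Player $i\in\{1,\dots,N\}$ controls $dX^i_t=\alpha^i_t\,dt+dW^i_t$ in $\mathbb X$. The Brownian motions are independent, and the initial positions are i.i.d. with law $m_0$. The player minimizes
$$J^i=\mathbb E\Big[\int_0^T\Big(\tfrac12|\alpha^i_t|^2+F^i(X_t)\Big)dt+G^i(X_T)\Big].$$
Here $F^i(x)=F(x_i,m_x)$ and $G^i(x)=G(x_i,m_x)$, where $m_x$ is the empirical measure of $x\in\mathbb X^N$. Our proofs also cover the convention in which $F^i,G^i$ use the empirical measure of the other $N-1$ players.

We write $m^N_t=m_{X_t}$, $\langle f,m\rangle=\int f\,dm$, and $d_1$ for the 1-Wasserstein distance. A cost is *smooth* if it and its derivatives of all orders in the space and measure variables are bounded and continuous.

For a feedback $\alpha(t,x)$, put
$$L=\partial_t+\tfrac12\Delta+\alpha\cdot D\qquad\text{on }[0,T]\times\mathbb X^N .$$
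The **closed-loop equilibrium** is given by the Nash system
$$Lu^i+\tfrac12(\alpha^i)^2+F^i=0,\qquad u^i(T)=G^i,\qquad \alpha^i=-D_iu^i. \tag{1}$$
The **open-loop equilibrium** is $\alpha_t=\alpha(t,X_t)$, where
$$L\alpha^i=D_iF^i,\qquad \alpha^i(T)=-D_iG^i. \tag{2}$$
In all our examples, for large $N$, both systems are uniquely solvable and give exact Nash equilibria (§3). The mean field game system of [LL, HMC] is
$$\begin{cases}-\partial_tu-\frac12u_{yy}+\frac12u_y^2=F(y,m_t),& u(T)=G(\cdot,m_T),\\ \partial_tm-\frac12m_{yy}-(mu_y)_y=0,& m|_{t=0}=m_0.\end{cases}\tag{3}$$
The convergence problem asks whether (3) describes the Nash equilibria as $N\to\infty$, and which of its solutions they select.

### 1.2 Previous results

**Convergence.** Cardaliaguet, Delarue, Lasry and Lions [CDLL] proved convergence when the master equation has a smooth solution, in particular for monotone costs. Without monotonicity, Fischer [F] and Lacker [L1, L2] showed that limit points are *weak* equilibria, which may be random. Convergence follows if the weak equilibrium is unique.

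Weak equilibria need not be mixtures of solutions of (3), and they can be reached by approximate Nash equilibria [L1]. Other limits also occur in ergodic games with punishment strategies [CR] and in deterministic games with irregular data [G]. To my knowledge, it was open whether uniqueness for (3) forces convergence of the exact equilibria (1) or (2). It also appears to have been open whether their limits are always mixtures of solutions of (3).

**Selection.** For potential games, the conjecture is that Nash equilibria select minimizers of the associated mean field control problem; see [CD, CDi, DJS]. It is known for:

- closed-loop equilibria of symmetric two-state models [CDFP, BZ];
- open-loop equilibria of linear-quadratic models [DF, CDi];
- open-loop equilibria of submodular potential games with generic initial data, by Daudin, Jackson and Seeger [DJS, Theorem 1.8].

The extension of the last result to closed-loop equilibria is raised in [DJS, Remark 1.1].

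**Dimension reduction.** Lasry, Lions and Seeger [LLS] reduced the master equation to a finite-dimensional hyperbolic system for costs of the form $\phi(y)\cdot g(\langle\phi,m\rangle)$, under algebraic and monotonicity conditions. We use costs of this form, but reduce the $N$-player system itself, without monotonicity.

### 1.3 New results

On $\mathbb T$, let
$$[\![F]\!]=\sup_m\|F(\cdot,m)\|_{C^4}+\sup_{m\ne m'}\frac{\|F(\cdot,m)-F(\cdot,m')\|_{C^4}}{d_1(m,m')}.$$

**Theorem 1 (uniqueness does not imply convergence).** *Let $\mathbb X=\mathbb T$. There are $T,\delta>0$ and a smooth cost $G_0$ such that the following holds for all smooth $F,G$ with $[\![F]\!]+[\![G-G_0]\!]\le\delta^2$, and for every $m_0$.*

*System (3) has exactly one solution $(u,m)$, and best-response iteration converges to it from every initial guess. Nevertheless, both the closed-loop and the open-loop equilibria satisfy:*

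(a) $\mathbb P\big(\sup_t d_1(m^N_t,m_t)\le\delta/100\big)\to0$;

(b) $\operatorname{Var}\langle\phi,m^N_T\rangle\ge\delta^2/500$ *for large $N$, where* $\phi(y)=\cos y+\cos2y$;

(c) $\frac1N\sum_iJ^i\ge\max_yu(0,y)+\delta/3$ *for large $N$.*

Thus every limit point of $m^N$ almost surely fails to be a solution of (3). Propagation of chaos fails along every subsequence, and the values do not converge to the mean field value.

**Theorem 2 (closed-loop equilibria need not minimize the potential).** *Let $\mathbb X=\mathbb R$, $T=1$ and $F=0$. There are a smooth bounded increasing function $\Psi$, a smooth convex function $f$, and a nonempty $d_1$-open set of initial laws with the following property. Let*
$$\mathcal G(m)=-f(\langle\Psi,m\rangle),\qquad G(y,m)=-\Psi(y)f'(\langle\Psi,m\rangle),$$
*so that $G$ is the linear functional derivative of $\mathcal G$. Then:*

(a) *the problem of minimizing $\mathbb E\int_0^1\frac12\alpha_t^2\,dt+\mathcal G(\mathrm{Law}\,X_1)$ has a unique optimal flow $m^-$;*

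(b) *the open-loop equilibria converge to $m^-$;*

(c) *the closed-loop equilibria converge to a different solution $m^+$ of (3).*

*Convergence means $\mathbb E\sup_td_1(m^N_t,m^\pm_t)\to0$.*

This game is submodular and, after a rescaling of space, satisfies Assumptions 1.6 and 1.7 of [DJS]. Its minimizer is stable in their sense, because $G$ does not depend on $m$ near $m^-_T$. So their theorem does not extend to closed-loop equilibria.

Both theorems follow from Theorem 3 below, which identifies the selection rule for a class of games with small-amplitude incentives. We do not settle the general open-loop conjecture [DJS, Conjecture 1.4], and we do not identify the random limits in Theorem 1.

The proof builds on three earlier ideas. Comparing the Nash system with the value of a player who has no influence comes from [CDLL]. The principle that few players can be influential at once comes from [L2]. Entropy solutions were used for selection in [CDFP, DF]. Our barriers resemble those of [BS] and the shifted comparison in [DJS]. The main new ingredient is Proposition 6, a pointwise estimate that is uniform in $N$ and remains valid inside shock layers.

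## 2. The reduction theorem

### 2.1 Setting

Let $\omega=1$ on $\mathbb T$ and $\omega(y)=1/\cosh y$ on $\mathbb R$. Fix smooth functions $\phi,\psi$ such that each derivative of positive order is bounded by a multiple of $\omega$. Fix a reference probability measure $\mu_0$. With $S_s=e^{s\partial_y^2/2}$ and $\tau=T-t$, set
$$\phi_t=S_\tau\phi,\qquad \psi_t=S_\tau\psi,\qquad \mu_t=S_t\mu_0,$$
$$a(t)=\langle\phi_t'\psi_t',\mu_t\rangle,\qquad \sigma^2(t)=\langle(\phi_t')^2,\mu_t\rangle,\qquad A(t)=\int_t^Ta(s)\,ds .$$
Assume $\sigma^2>0$ on $[0,T]$.

Let $g:\mathbb R\to[-1,1]$ be smooth, nondecreasing and nonconstant, with bounded derivatives. For $K\in\mathbb R$ and small $\delta>0$, consider
$$G(y,m)=-\big(K+\delta\psi(y)\big)\,g\big(\langle\phi,m\rangle/\delta\big)+G_1(y,m). \tag{4}$$
On $\mathbb T$ we allow smooth $F,G_1$ with $[\![F]\!]+[\![G_1]\!]\le\delta^2$. On $\mathbb R$ we take $F=G_1=0$.

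Small $\delta$ does not give uniqueness, because the argument of $g$ contains $1/\delta$. The term containing $K$ is independent of $y$, so it has no effect on the equilibrium flows of (3).

We treat three cases, each with an effective parameter $k$ and an error size $\kappa$.

| Case | Equilibrium | Controls | Range of $K$ | $k$ | $\kappa$ |
|---|---|---|---|---|---|
| OL | open-loop | $\mathbb R$ | $\mathbb R$ | $0$ | $\delta$ |
| CL | closed-loop | $\mathbb R$ | $[-\frac1{50},\frac1{50}]$ | $K$ | $\delta+K^2$ |
| CB | closed-loop | $[-M\delta,M\delta]$ | $\mathbb R$ | $K$ | $\delta$ |

In case CB, the control $\alpha^i$ in (1) is the projection of $-D_iu^i$ onto the control set. We require $M\ge M_0$, where $M_0\ge\|\psi'\|_\infty+1$ is defined in §4.

**Constants.** The letter $C$ and the notation $O(\cdot)$ involve constants depending only on $\phi,\psi,\mu_0,T$, and in case CB also on $K,M$. They never depend on $g,\delta,F,G_1$ or $N$. We always assume that $\delta\le1/C$ for a suitable such constant, and that $N$ is large depending on all the data. The letter $c_*$ denotes a constant independent of $N$ that may depend on everything else.

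When $\mathbb X=\mathbb T$, $\mu_0$ is uniform and $\phi,\psi$ are trigonometric polynomials, **every constant $C$ below grows at most polynomially in $T$**. In that case the only Gronwall factors in the proofs are of the form $e^{C\delta T}$, which the restriction on $\delta$ keeps bounded.

### 2.2 Statement

Let $\gamma(x)=g(\langle\phi,m_x\rangle/\delta)$. The equilibrium forecast of this quantity is
$$p(t,x)=\mathbb E_{t,x}\,\gamma(X_T),\qquad\text{so that}\quad Lp=0,\quad |p|\le1 .$$
Define the reduced variable and a weak distance to the reference flow by
$$z(t,m)=\langle\phi_t,m\rangle/\delta,\qquad q(t,m)=\|S_{\tau/2}(m-\mu_t)\|_{H^{-3}} .$$
The function $q$ is bounded by $C$ and is $C$-Lipschitz in $m$ for $d_1$. On $\mathbb T$ we also have $q\le Ce^{-\tau/4}$.

Set $\Omega(s)=\int_0^se^{2kr}dr$ and $\Phi(s)=\int_0^sre^{2kr}dr$. Let $P(t,z)$ be such that $\Omega(P)$ is the Kruzhkov entropy solution [K], backward in time, of
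$$\partial_t\Omega(P)+a(t)\,\partial_z\Phi(P)=0,\qquad P(T)=g. \tag{5}$$
We choose $P(t,\cdot)$ nondecreasing.

**Theorem 3 (reduction and selection rule).** *In each of the three cases, with $z=z(t,m_x)$ and $\eta=C(\kappa+q(t,m_x))$,*
$$P(t,z-\eta)-o(1)\ \le\ p(t,x)\ \le\ P(t,z+\eta)+o(1),$$
*where $o(1)\to0$ as $N\to\infty$, uniformly on $[0,T]\times\mathbb X^N$.*

Smooth solutions of (5) solve $\partial_tP+aPP_z=0$ for every $k$, but the shocks depend on $k$. For terminal datum $\operatorname{sign}(z-\theta)$, if $a\ge0$ on $[t,T]$, the Rankine–Hugoniot condition gives
$$P(t,z)=\operatorname{sign}\big(z-\theta+s_kA(t)\big),\qquad s_k=\frac{\int_{-1}^1re^{2kr}dr}{\int_{-1}^1e^{2kr}dr}=\coth2k-\frac1{2k}, \tag{6}$$
with $s_0=0$.

The reason is that the shock layer has width of order $1/N$. Inside it, a single player has an effect of order one on the outcome, and a closed-loop player uses this influence to pursue the common reward $Kg$.

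## 3. Estimates uniform in the number of players

For fixed $N$, systems (1) and (2) are semilinear parabolic systems. Each has a unique classical solution with bounded gradient near $t=T$, and this solution continues backward as long as it and its gradient stay bounded. The estimates below hold on every interval of existence. They bound $\alpha$, after which the maximum principle and Lemma 4 bound the solution and its gradient. So the solutions are global.

The usual verification argument shows that (1) gives a Nash equilibrium. By Pontryagin's principle and uniqueness for nondegenerate forward-backward SDEs [MPY, D], the only possible open-loop equilibrium is (2). It is an equilibrium because $|D_i^2F^i|+|D_i^2G^i|\le C\delta$, which makes $J^i$ convex in $\alpha^i$.

Below, $|\cdot|$ is the Euclidean or Hilbert–Schmidt norm, with no normalization by $N$.

**Lemma 4.** *Let $h:[t_0,T]\times\mathbb X^N\to\mathbb R^n$ be such that $h$, $Dh$ and $Lh$ are bounded and continuous. Then*
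$$\mathbb E_{t,x}\int_t^T|Dh|^2\le\|h(T)\|_\infty^2+2\|h\|_\infty\,\mathbb E_{t,x}\int_t^T|Lh|, \tag{7}$$
*where the integrands are evaluated along $X$. If $|\alpha|\le\lambda$, then*
$$\|Dh\|_\infty\le8\lambda\|h\|_\infty+2\|Dh(T)\|_\infty+\lambda^{-1}\|Lh\|_\infty. \tag{8}$$

*Proof.* Estimate (7) is Itô's formula applied to $L|h|^2=2h\cdot Lh+|Dh|^2$.

For a standard Gaussian vector $Z$, the heat semigroup on $\mathbb X^N$ satisfies $D_jS_sh(x)=s^{-1/2}\,\mathbb E[h(x+\sqrt sZ)Z_j]$. Bessel's inequality gives $|DS_sh|\le s^{-1/2}\|h\|_\infty$, independently of $N$ and $n$.

Apply Duhamel's formula to $(\partial_t+\frac12\Delta)h=Lh-\alpha\cdot Dh$, from $t$ to $\min(T,t+(4\lambda)^{-2})$. This gives
$$\|Dh\|_\infty\le4\lambda\|h\|_\infty+\|Dh(T)\|_\infty+\frac1{2\lambda}\big(\|Lh\|_\infty+\lambda\|Dh\|_\infty\big),$$
which is (8). ∎

Consider an outsider at position $y$ who observes the $N$ players but does not influence them. Omitting the $K$ term, the outsider's value $v(t,y,x)$ solves
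$$Lv+\tfrac12v_{yy}-\tfrac12v_y^2+F(y,m_x)=0,\qquad v(T)=-\delta\psi(y)\gamma(x)+G_1(y,m_x). \tag{9}$$
Here $L$ acts on $(t,x)$. This is a scalar parabolic equation whose coefficients do not depend on $y$, so its solution is smooth in $y$.

**Lemma 5.** *The following estimates hold.*

(i) $|v|\le C\delta$, *and* $|\partial_y^nv|\le C\delta\,\omega(y)$ *for* $1\le n\le4$.

(ii) $|v+\delta\psi_t(y)p|+|v_y+\delta\psi_t'(y)p|\le C\delta^2$.

(iii) *Define $V\ge0$ by $V(t,x)^2=\sum_i\sup_y\big(|D_iv|^2+|D_iv_y|^2\big)$. Then $\mathbb E_{t,x}\int_t^TV^2\le C\delta^2$. Moreover, $V\le C\delta\lambda$ whenever $\lambda\ge\max(\|\alpha\|_\infty,\delta\sqrt N)$.*

*Proof.* (i) Differentiating (9) gives
$$\big(L+\tfrac12\partial_y^2-v_y\partial_y\big)\partial_y^nv=R_n-\partial_y^nF,$$
where
$$R_1=0,\quad R_2=v_{yy}^2,\quad R_3=3v_{yy}v_{yyy},\quad R_4=4v_{yy}v_{yyyy}+3v_{yyy}^2 .$$
By the maximum principle, $b(t)=\max_{1\le n\le4}\|\partial_y^nv(t)\|_\infty$ satisfies $b(t)\le C\delta+7\int_t^Tb^2$. Hence $b\le C\delta$ for small $\delta$. It follows that $v$ is global and $|v|\le C\delta$. This proves (i) on $\mathbb T$.

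On $\mathbb R$, take $n=1,2,3,4$ in turn. The equation for $\partial_y^nv$ is linear, with zero-order coefficient $O(\delta)$ and source $O(\delta\omega)$. Since $|\omega'|,|\omega''|\le\omega$, comparison with $C\delta e^{3\tau}\omega$ gives the weighted bound.

(ii) The function $h=v+\delta\psi_tp$ solves $(L+\frac12\partial_y^2)h=\frac12v_y^2-F$, with $h(T)=G_1$. Apply the maximum principle to $h$ and $h_y$.

(iii) Regard $v(t,\cdot,x)$ as an element of the Hilbert space $\mathcal H$ with norm
$$\|h\|_{\mathcal H}^2=h(0)^2+\int_{\mathbb X}\frac{(h')^2+(h'')^2}{\omega}\,dy .$$
Since $\omega$ is bounded and integrable, $\|h\|_{C^1}\le C\|h\|_{\mathcal H}$. Thus $V^2\le C\sum_i\|D_iv\|_{\mathcal H}^2$.

By (i) and (9), $\|v\|_{\mathcal H}+\|Lv\|_{\mathcal H}\le C\delta$. Also $\sum_i\|D_iv(T)\|^2_{\mathcal H}\le c_*/N$. Apply Lemma 4 to the first $n$ coordinates of $v$ in an orthonormal basis of $\mathcal H$, and let $n\to\infty$. ∎

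Put $\beta^i=\delta\psi_t'(x_i)\,p(t,x)$. Let $\tilde\alpha^i=-D_iu^i$ in the closed-loop cases, and $\tilde\alpha=\alpha$ in case OL. Thus $\tilde\alpha$ differs from $\alpha$ only in case CB.

**Proposition 6.** *At every $(t,x)$,*
$$|\alpha|\le C\delta\sqrt N,\qquad |\tilde\alpha-\beta-kDp|\le C\kappa\,\delta\sqrt N. \tag{10}$$

*Proof.* **Case OL.** The maximum principle gives $|\alpha^i|\le C\delta$. We have
$$L(\alpha^i-\beta^i)=D_iF^i-\delta\psi_t''(x_i)(\alpha^ip+D_ip),\qquad (\alpha^i-\beta^i)(T)=O(\delta^2).$$
Hence $|\alpha-\beta|\le C\delta^2\sqrt N+C\delta\,\mathbb E\int|Dp|$. By (7), $\mathbb E\int|Dp|^2\le1$, and (10) follows.

**Closed loop: the remainder.** Define
$$r^i=u^i+Kp-v(t,x_i,x),\qquad e^i=\alpha^i+v_y(t,x_i,x).$$
In what follows, $D_iv$ is the derivative in the population variable only, evaluated afterwards at $y=x_i$. Then
$$\tilde\alpha^i=-v_y+KD_ip-D_iv-D_ir^i. \tag{11}$$
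Since $|v_y|\le(\|\psi'\|_\infty+1)\delta$, the point $-v_y$ lies in the control set. Projection onto that set is a contraction, so
$$|e|\le|K||Dp|+V+|Dr|. \tag{12}$$

The chain rule and (9) give
$$L[v(t,x_i,x)]=\tfrac12v_y^2-F(x_i,m_x)+\alpha^iv_y+D_iv_y.$$
Subtracting this from (1) completes a square:
$$Lr^i=-\tfrac12(e^i)^2-D_iv_y+\big(F(x_i,m_x)-F^i\big).$$
The last bracket, $r^i(T)$ and all $D_jr^i(T)$ vanish if the costs use $m_x$. Under the other convention, each is at most $c_*/N$ in absolute value. In either case,
$$|Lr|\le\tfrac12\Big(\sum_i|e^i|^4\Big)^{1/2}+V+\frac{c_*}{\sqrt N},\qquad |r(T)|\le\frac{c_*}{\sqrt N},\qquad |Dr(T)|\le c_*. \tag{13}$$

Let
$$\Lambda(t)=\|r(T)\|_\infty+\sup_{s\ge t,\,x}\mathbb E_{s,x}\int_s^T|Lr| .$$
This function is continuous, and $|r|\le\Lambda(t)$ on $[t,T]$. For $s\ge t$, estimate (7) gives $\mathbb E_{s,x}\int_s^T|Dr|^2\le2\Lambda(t)^2$. By (12) and Lemma 5,
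$$\mathbb E_{s,x}\int_s^T|e|^2\le3K^2+C\delta^2+6\Lambda(t)^2. \tag{14}$$

**Case CL.** Since $(\sum|e^i|^4)^{1/2}\le|e|^2$, estimates (13) and (14) give
$$\Lambda\le c_0+3\Lambda^2,\qquad c_0=\tfrac32K^2+C\delta<\tfrac1{12}.$$
So $\Lambda$ never equals $2c_0$. Since $\Lambda(T)<2c_0$, continuity yields $\Lambda\le3K^2+C\delta$.

Set
$$\lambda=(\|\psi'\|_\infty+1)\delta\sqrt N+\|e\|_\infty,\qquad \vartheta=\|e\|_\infty/\lambda\le1 .$$
Then $|\alpha|\le\lambda$. By (8), Lemma 5 and (13),
$$|Dp|\le9\lambda,\qquad V\le C\delta\lambda,\qquad |Dr|\le\big(24K^2+C\delta+\tfrac12\vartheta^2\big)\lambda .$$
Insert these bounds in (12) and use $\vartheta^2\le\vartheta$. We obtain
$$\vartheta\le18|K|+48K^2+C\delta\le\tfrac12 .$$
Therefore $\lambda\le C\delta\sqrt N$ and $|Dr|\le C(K^2+\delta)\lambda$. Now (11) and Lemma 5(ii) give (10).

**Case CB.** Here $|e^i|\le2M\delta$, so $(\sum|e^i|^4)^{1/2}\le2M\delta|e|$. By (13), (14) and Cauchy–Schwarz, $\Lambda\le C\delta(1+\Lambda)$. Hence $\Lambda\le C\delta$.

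Take $\lambda=M\delta\sqrt N$. Then $V+|Lr|\le C\delta\lambda$, and (8) gives $|Dr|\le C\delta\lambda$. Again (11) gives (10). ∎

## 4. Proof of Theorem 3

Put $\varepsilon=1/(N\delta^2)$. We compare $p$ with solutions of the one-dimensional equation
$$\partial_tP+aPP_z+\varepsilon\sigma^2\big(\tfrac12P_{zz}+kP_z^2\big)=0. \tag{15}$$

**Lemma 7.** *For small $\varepsilon$, equation (15) has smooth solutions $P^\pm$, with values in $[-2,2]$, such that:*

(i) $P^-(T)<g<P^+(T)$. *Uniformly in $t$, $P^+$ tends to a limit greater than $\sup g$ as $z\to+\infty$, and $P^-$ tends to a limit less than $\inf g$ as $z\to-\infty$.*

(ii) $0<\varepsilon P_z^\pm\le C_1$ *and* $\varepsilon|P^\pm_{zz}|\le C_1P^\pm_z$, *where $C_1$ depends only on $a,\sigma,T$ and a bound for $|k|$.*

(iii) $P^\pm\to P$ *in $C([0,T];L^1_{\rm loc})$ as $\varepsilon\to0$.*

*Proof.* Let $\chi=\Omega^{-1}$ and $c=a/\sigma^2$. In the variable $w=\Omega(P)$, equation (15) becomes the viscous conservation law
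$$\partial_tw+\sigma^2\big(c\,\chi(w)w_z+\tfrac\varepsilon2w_{zz}\big)=0 .$$
Solve it with terminal data
$$w^\pm(T)=\Omega(g)*\rho_\varepsilon\pm\sqrt\varepsilon,\qquad \rho_\varepsilon(z)=\frac1{\pi\varepsilon\cosh(z/\varepsilon)} .$$
The mollification error is at most $c_*\varepsilon$. The maximum principle gives $|\chi(w)|\le2$ and $w_z>0$. Since the drift is bounded, the limits at $\pm\infty$ are preserved, uniformly in $t$. This proves (i).

Define $Y=\partial_tw/\sigma^2$ and the linearized operator
$$\mathcal Mh=\partial_th+\sigma^2\big(c\,(\chi(w)h)_z+\tfrac\varepsilon2h_{zz}\big).$$
Differentiating the equation gives
$$\mathcal Mw_z=0,\qquad \mathcal MY=-c'\chi(w)w_z .$$
Because $\varepsilon|\rho_\varepsilon'|\le\rho_\varepsilon$, we have $\varepsilon|w_{zz}|\le w_z$ at time $T$. Set
$$b(t)=\tfrac12+2|c(T)|+2\int_t^T|c'| .$$
The functions $bw_z\pm Y$ are nonnegative at time $T$ and satisfy $\mathcal M(bw_z\pm Y)\le0$. Hence $|Y|\le bw_z$ everywhere.

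The equation now gives $\varepsilon|w_{zz}|\le Cw_z$. Integrating in $z$ gives $\varepsilon w_z\le C$. Composing with $\chi$ proves (ii).

Finally, $w$ is bounded and monotone, and $|\partial_tw|\le Cw_z$. So the family is precompact in $C([0,T];L^1_{\rm loc})$. Its vanishing-viscosity limits are entropy solutions with datum $\Omega(g)$, and uniqueness [K] proves (iii). ∎

For trigonometric polynomials and uniform $\mu_0$, the functions $a$ and $\sigma^2$ are finite sums of exponentials $e^{-n^2\tau}$. Every exponential occurring in $a$ has a positive coefficient in $\sigma^2$. So $c$ and $c'$ are bounded independently of $T$, and $C_1$ is polynomial in $T$.

We can now define
$$M_0=\|\psi'\|_\infty+1+|K|C_1(\|\phi'\|_\infty+1).$$

The next lemma controls the variables discarded by the reduction.

**Lemma 8.** *Let $Q(t,x)=(\delta^2+q(t,m_x)^2)^{1/2}$. Then $|D_iQ|\le C/N$ and $LQ\le C\delta$. For every probability measure $m$,*
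$$|\langle\phi_t'\psi_t',m\rangle-a(t)|+|\langle(\phi_t')^2,m\rangle-\sigma^2(t)|\le Cq(t,m). \tag{16}$$

*Proof.* The Dirac mass at $y$ is a $C^2$ function of $y$ with values in $H^{-3}$, with bounded derivatives. Thus $\xi=S_{\tau/2}(m_x-\mu_t)$ satisfies
$$\|D_i\xi\|_{H^{-3}}\le C/N,\qquad (\partial_t+\tfrac12\Delta)\xi=\tfrac14\xi_{yy}.$$
The function $(\delta^2+\|\cdot\|^2)^{1/2}$ has gradient of norm at most $1$ and Hessian of norm at most $1/\delta$. Also $(\xi,\xi_{yy})_{H^{-3}}\le0$. Therefore $|D_iQ|\le C/N$ and, by (10),
$$LQ\le\frac C{N\delta}+|\alpha||DQ|\le C\delta .$$

For frequencies $n_1,n_2$ we have $n_1^2+n_2^2\ge\frac12(n_1+n_2)^2$. Hence $\phi_t'\psi_t'=S_{\tau/2}h$ for a function $h$ with $|\hat h|\le C|\widehat{\phi'}|*|\widehat{\psi'}|$. In particular $\|h\|_{H^3}\le C$. The same holds for $(\phi_t')^2$, and (16) follows by duality. ∎

*Proof of Theorem 3.* Write $z=z(t,m_x)$. Then
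$$(\partial_t+\tfrac12\Delta)z=0,\qquad D_iz=\frac{\phi_t'(x_i)}{N\delta}.$$
By (16),
$$|Dz|\le C\sqrt\varepsilon,\qquad |Dz|^2=\varepsilon\big(\sigma^2+O(Q)\big),\qquad \beta\cdot Dz=ap+O(Q). \tag{17}$$

Let $B\ge1$ and $b>0$ be constants to be chosen, with $B\delta\le1$. Set
$$\Pi=\tau(BQ+b)+\nu\sum_i\sqrt{1+x_i^2},\qquad \zeta=z+\Pi,\qquad \bar p=P^+(t,\zeta).$$
On $\mathbb T$ the last term of $\Pi$ is omitted. On $\mathbb R$ we take $0<\nu\le\delta/N$. By Lemma 8 and (10),
$$|D_i\Pi|\le CB/N,\qquad L\Pi\le-BQ-b+CB\delta .$$
In particular $|D\Pi|\le CB\delta\sqrt\varepsilon$. So both $|D\zeta|^2$ and $D\zeta\cdot Dz$ equal $\varepsilon(\sigma^2+O(Q+B\delta))$.

We claim that $p<\bar p$. By Lemma 7(i), this holds at $t=T$. On $\mathbb R$ it also holds for large $|x|$, uniformly in $t$. If the claim fails, there is a latest time $t<T$ at which the two functions touch, say at $x$. At that point,
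$$p=P^+,\qquad Dp=P^+_zD\zeta,\qquad L\bar p\ge Lp=0 .$$

In case CB, we have $|D_i\zeta|\le(\|\phi'\|_\infty+1)/(N\delta)$ for small $\delta$. Lemma 7(ii) then gives $|\beta^i+kD_ip|\le M_0\delta$ at the touching point. So projection onto the control set does not increase the error in (10). In all three cases, therefore, (10) holds at this point with $\alpha$ in place of $\tilde\alpha$.

Using (17), $\delta\sqrt{N\varepsilon}=1$ and $\varepsilon P_z^+\le C_1$, we obtain
$$Lz=\alpha\cdot Dz=aP^++k\varepsilon\sigma^2P_z^++O(Q+B\delta+\kappa).$$
Equation (15) and the bound $\varepsilon|P_{zz}^+|\le C_1P_z^+$ now give
$$\begin{aligned}L\bar p&=\partial_tP^++P_z^+(Lz+L\Pi)+\tfrac12P_{zz}^+|D\zeta|^2\\&\le P_z^+\big[C_2(Q+B\delta+\kappa)-BQ-b\big],\end{aligned}$$
where $C_2\ge1$ is independent of $B$ and $b$. Choose
$$B=C_2,\qquad b=C_2(B\delta+\kappa)+\delta.$$
Then $L\bar p<0$, a contradiction. This proves the claim.

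Letting $\nu\to0$ gives $p\le P^+(t,z+C(\kappa+q))$. The same argument with $P^-(t,z-\Pi)$ gives the corresponding lower bound.

For fixed $\delta$, the arguments of $P^\pm$ in these bounds stay in a bounded set. On that set, monotonicity and Lemma 7(iii) give, uniformly,
$$P^+(t,s)\le\frac1\delta\int_s^{s+\delta}P^+(t,s')\,ds'\le P(t,s+\delta)+o(1).$$
The estimate for $P^-$ is symmetric. Enlarging $C$ completes the proof. ∎

## 5. Proof of Theorem 1

We first describe best responses in the mean field game.

**Lemma 9.** *In the setting of §2, let $\bar\gamma\in[-1,1]$ and let $\hat m$ be a continuous flow of measures. Let $u$ solve the Hamilton–Jacobi equation in (3) with running cost $F(y,\hat m_t)$ and terminal cost $-\delta\bar\gamma\psi+G_1(\cdot,\hat m_T)$. Let $m_t$ be the law of the diffusion with drift $-u_y$ started from $m_0$. Then*
$$|u_{yy}|\le C\delta,\qquad |u+\delta\bar\gamma\psi_t|+|u_y+\delta\bar\gamma\psi_t'|\le C\delta^2,\qquad q(t,m_t)\le q(0,m_0)+C\delta,$$
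*and*
$$z(t,m_t)=z(0,m_0)+\bar\gamma\big(A(0)-A(t)\big)+O\big(\delta+q(0,m_0)\big). \tag{18}$$

*Proof.* The bounds on $u$ follow from the proof of Lemma 5(i)–(ii), with the $x$ variable omitted.

The drift is $O(\delta)$, so $d_1(m_t,S_tm_0)\le C\delta$. Since $\tau/2+t\ge T/2$, we also have $q(t,S_tm_0)\le q(0,m_0)$. This gives the bound on $q$.

Finally,
$$\frac d{dt}z(t,m_t)=-\frac1\delta\langle u_y\phi_t',m_t\rangle=\bar\gamma a(t)+O\big(\delta+q(t,m_t)\big)$$
by (16). Integrate in time. ∎

### The example

Take $\mathbb X=\mathbb T$, $\mu_0$ uniform, $K=0$, and
$$\phi=\cos y+\cos2y,\qquad \psi=1-\cos y+\cos2y,\qquad T=4\log(1/\delta).$$
Our constants are polynomial in $T$, so $C\delta\to0$ as $\delta\to0$. All previous results therefore apply for small $\delta$, and terms written $O(\delta)$ can be made as small as we wish.

Direct computation gives
$$a(t)=\tfrac12(4e^{-4\tau}-e^{-\tau}),\qquad A(t)=\tfrac12(e^{-\tau}-e^{-4\tau}).$$
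Thus $a<0$ before $t_*=T-\frac13\log4$, and $a>0$ afterwards. Put
$$A_*=A(t_*)=\tfrac38\,4^{-1/3}=0.236\ldots$$
By the choice of $T$, for every probability measure $m$,
$$A(0)+|z(0,m)|+q(0,m)=O(\delta). \tag{19}$$
Choose $g$ equal to $-1$ on $(-\infty,-0.55A_*]$ and to $1$ on $[-0.45A_*,\infty)$. Define
$$G_0(y,m)=-\delta\psi(y)\,g(\langle\phi,m\rangle/\delta),\qquad G_1=G-G_0 .$$

### Uniqueness for the mean field game

By (18) and (19), the best response $m$ to any flow satisfies $z(T,m_T)=O(\delta)$. Hence $g(z(T,m_T))=1$. After one step, best-response iteration therefore coincides with the iteration for the terminal cost $-\delta\psi+G_1$.

The latter map is a contraction. Indeed, let two input flows be at uniform $d_1$-distance $d$, and let $u,\tilde u$ be the corresponding values. The difference $u_y-\tilde u_y$ solves a linear equation with zero-order coefficient $O(\delta)$, and with source and terminal value at most $\delta^2d$. So $|u_y-\tilde u_y|\le C\delta^2d$. Coupling the two diffusions with the same noise shows that the output flows are at distance at most $C\delta^2d$.

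Thus (3) has a unique solution $(u,m)$, which attracts every best-response iteration. By Lemma 9 with $\bar\gamma=1$,
$$\begin{gathered}z(t_*,m_{t_*})=-A_*+O(\delta),\qquad z(T,m_T)=O(\delta),\\ q(t,m_t)=O(\delta),\qquad u(0,\cdot)=-\delta+O(\delta^2).\end{gathered} \tag{20}$$

### The reduced equation

Here $k=0$ for both kinds of equilibrium. For terminal datum $\operatorname{sign}(z-\theta)$, formula (6) gives a stationary shock on $[t_*,T]$. Before $t_*$ the flux has the opposite sign, so the shock opens into a rarefaction:
$$P(t,z)=\max\Big(-1,\ \min\Big(1,\ \frac{z-\theta}{A_*-A(t)}\Big)\Big),\qquad t<t_* .$$
Our $g$ lies between the steps at $\theta=-0.45A_*$ and $\theta=-0.55A_*$. By comparison of entropy solutions,
$$P(t_*,z)=-1\quad\text{for }z<-0.55A_*, \tag{21}$$
and $0.45-O(\delta)\le P(0,z)\le0.55+O(\delta)$ when $z=O(\delta)$. Theorem 3 and (19) give, for large $N$,
$$0.4\le p(0,x)\le0.6\qquad\text{for all }x\in\mathbb T^N. \tag{22}$$
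By contrast, the mean field equilibrium forecasts the value $1$.

### Proof of (a)

Note that $|\phi_t'|\le3$ and $0.45A_*>0.106$. On the event $d_1(m^N_{t_*},m_{t_*})\le\delta/100$, estimate (20) gives
$$z(t_*,m^N_{t_*})\le-A_*+0.03+O(\delta),\qquad q(t_*,m^N_{t_*})=O(\delta).$$
By Theorem 3 and (21), $p(t_*,X_{t_*})\le-1+o(1)$ on this event. Hence, on this event,
$$\mathbb P\big(\gamma(X_T)=1\mid X_{t_*}\big)\le\tfrac12\big(1+p(t_*,X_{t_*})\big)=o(1).$$
But $d_1(m^N_T,m_T)\le\delta/100$ implies $z(T,m^N_T)\ge-0.03-O(\delta)$, and therefore $\gamma(X_T)=1$. So the probability that both distances are at most $\delta/100$ tends to zero.

### Proof of (b)

By Lemma 8 and (19), $\mathbb EQ(t,X_t)=O(\delta)$ for all $t$. By (10) and (17), $Lz=ap+O(Q)$. Since $p(t,X_t)$ is a martingale,
$$\mathbb Ez(T,m^N_T)=\mathbb Ez(0,m_0^N)+A(0)\,\mathbb Ep(0,X_0)+O(\delta)=O(\delta).$$
By (22), $\mathbb E\gamma(X_T)\le0.6$, so $\mathbb P(\gamma(X_T)<1)\ge1/5$. On that event, $z(T,m^N_T)<-0.106$. Thus
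$$\operatorname{Var}z(T,m^N_T)\ge\tfrac15(0.1)^2=\tfrac1{500},$$
which is (b).

### Proof of (c)

By (10), the average control cost is $O(\delta^2)$. Also $\langle\psi,m^N_T\rangle=1+O(Q(T,X_T))$. Therefore
$$\frac1N\sum_iJ^i=-\delta\,\mathbb Ep(0,X_0)+O(\delta^2)\ge-0.6\,\delta-O(\delta^2).$$
Comparing with (20) proves (c). Fixing $\delta$ small enough completes the proof. ∎

**Remark.** The proof also works in case CB with $M=4$, because the constraint is inactive in the mean field game. That game has bounded costs and a compact action set, so [L2] applies. Its exact Markov equilibria thus have limit points that are weak equilibria and are almost surely different from the unique strong equilibrium.

## 6. Proof of Theorem 2

Take $\mathbb X=\mathbb R$, $T=1$, $\phi=\psi=\tanh$, and $\mu_0$ the standard Gaussian law. Then $a=\sigma^2>0$. Write $A=A(0)$.

For $0<K\le1/50$, set $\theta=As_K/2$. Choose $g$ equal to $-1$ on $(-\infty,\theta/2]$ and to $1$ on $[3\theta/2,\infty)$. Let $\Gamma$ be the primitive of $g$ with $\Gamma(\theta/2)=\theta/2$, and define
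$$\Psi=K+\delta\tanh,\qquad f(s)=\delta^2\,\Gamma\big((s-K)/\delta^2\big).$$
Then $\mathcal G(m)=-\delta^2\Gamma(z(T,m))$, and the cost $G$ of Theorem 2 is exactly (4).

We have $s_K=\frac23K+O(K^3)$. In cases OL and CL, the constant of Theorem 3 is independent of $K$ and $g$. We may therefore fix $K$ so small that $CK^2<\theta/8$, and then take $\delta$ small relative to $\theta$.

Consider any $m_0$ with $d_1(m_0,\mu_0)<\delta^2$. Since $\phi_0$ is odd,
$$|z(0,m_0)|+q(0,m_0)=O(\delta). \tag{23}$$
The same bound holds for $m_0^N$ with probability tending to one.

Let $(u^\pm,m^\pm)$ be given by Lemma 9 with $\bar\gamma=\pm1$. Then $z(T,m_T^\pm)=\pm A+O(\delta)$. Since $0<3\theta/2<3A/4$, we have $g(z(T,m_T^\pm))=\pm1$. So $(u^\pm\mp K,m^\pm)$ are two distinct solutions of (3).

### Proof of (a)

By verification,
$$c_\pm:=\langle u^\pm(0),m_0\rangle=\min_\alpha\mathbb E\Big[\int_0^1\tfrac12\alpha_t^2\,dt\mp\delta\tanh X_1\Big],$$
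and the minimum is attained only by $\alpha_t=-u_y^\pm(t,X_t)$. Since $u^-(t,y)=u^+(t,-y)$ and $\mu_0$ is symmetric,
$$|c_+-c_-|\le C\delta\,d_1(m_0,\mu_0)\le C\delta^3 .$$

Consider any control, and put $z=\delta^{-1}\mathbb E\tanh X_1$.

- If $z\ge\theta/2$, then $\Gamma(z)\le z$. The cost is at least $c_+$.
- If $z\le\theta/2$, then $\Gamma(z)=\theta-z$. The cost is at least $c_--\delta^2\theta$, with equality exactly for the control producing $m^-$.

For small $\delta$ we have $c_--\delta^2\theta<c_+$. Hence $m^-$ is the unique minimizer.

### The forecasts

We use (6) and comparison with step data.

In the open-loop case, $k=0$ and $P(0,z)=-1$ for $z<\theta/2$.

In the closed-loop case, $k=K$ and $P(0,z)=1$ for
$$z>3\theta/2-As_K=-\theta/2.$$

By (23) and the choice of $K$ and $\delta$, we have $|z(0,m_0^N)|+\eta<\theta/2$ with probability tending to one. Theorem 3 gives
$$\mathbb Ep(0,X_0)\to\begin{cases}-1&\text{in the open-loop game,}\\+1&\text{in the closed-loop game.}\end{cases} \tag{24}$$
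In both cases, $\mathbb Ep(t,X_t)$ does not depend on $t$.

### Proof of (b) and (c)

In the open-loop game, the function $h^i=\alpha^i+u_y^-(t,x_i)$ satisfies
$$Lh^i=u^-_{yy}(t,x_i)h^i,\qquad |h^i(T)|\le C\delta(1+\gamma)+c_*/N .$$
The maximum principle gives $|h^i|\le C\delta(1+p)+c_*/N$.

In the closed-loop game, the function $h=v_y-u_y^+$ satisfies
$$\big(L+\tfrac12\partial_y^2-v_y\partial_y\big)h=u^+_{yy}h,\qquad |h(T)|\le C\delta(1-\gamma).$$
Hence $|h|\le C\delta(1-p)$, and so
$$|\alpha^i+u_y^+(t,x_i)|\le|e^i|+C\delta(1-p).$$
By (14) and the bound on $\Lambda$, we have $\mathbb E\int_0^1|e|^2\le C$. Thus $\frac1N\sum_i\mathbb E\int_0^1|e^i|\le C/\sqrt N$.

Together with (24), these estimates give
$$\frac1N\sum_i\mathbb E\int_0^1\big|\alpha_t^i+u_y^\pm(t,X_t^i)\big|\,dt\to0,$$
with the minus sign for open-loop and the plus sign for closed-loop equilibria.

Let $\bar X^i$ solve $d\bar X_t^i=-u_y^\pm(t,\bar X_t^i)\,dt+dW_t^i$ with $\bar X_0^i=X_0^i$. Since $u_y^\pm$ is Lipschitz, Gronwall's lemma gives
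$$\frac1N\sum_i\mathbb E\sup_t|X_t^i-\bar X_t^i|\to0 .$$
The processes $\bar X^i$ are i.i.d. with marginals $m_t^\pm$. The law of large numbers in the 1-Wasserstein distance on path space proves (b) and (c). ∎

**Remark.** Keep $g$ and $\delta$ fixed, and replace $K$ by $0$ in (4). This changes neither the equilibrium flows of (3) nor the potential $\mathcal G$. The same proof shows that the closed-loop equilibria now converge to $m^-$. So no selection rule that depends only on the mean field equilibrium flows and the control problem can describe the closed-loop limit in general.

## References

- **[BS]** G. Barles, P. E. Souganidis, A new approach to front propagation problems: theory and applications, *Arch. Ration. Mech. Anal.* 141 (1998).
- **[BZ]** E. Bayraktar, X. Zhang, On non-uniqueness in mean field games, arXiv:1908.06207.
- **[CD]** A. Cecchin, F. Delarue, Selection by vanishing common noise for potential finite state mean field games, arXiv:2005.12153.
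- **[CDFP]** A. Cecchin, P. Dai Pra, M. Fischer, G. Pelino, On the convergence problem in mean field games: a two state model without uniqueness, arXiv:1810.05492.
- **[CDi]** A. Cecchin, J. Dianetti, Convergence for linear quadratic potential mean field games, arXiv:2602.14842.
- **[CDLL]** P. Cardaliaguet, F. Delarue, J.-M. Lasry, P.-L. Lions, *The Master Equation and the Convergence Problem in Mean Field Games*, Ann. of Math. Studies 201, 2019.
- **[CR]** P. Cardaliaguet, C. Rainer, An example of multiple mean field limits in ergodic differential games, *NoDEA* 27 (2020).
- **[D]** F. Delarue, On the existence and uniqueness of solutions to FBSDEs in a non-degenerate case, *Stochastic Process. Appl.* 99 (2002).
- **[DF]** F. Delarue, R. Foguen Tchuendom, Selection of equilibria in a linear quadratic mean-field game, arXiv:1808.09137.
- **[DJS]** S. Daudin, J. Jackson, B. Seeger, A selection principle for submodular potential mean field games, arXiv:2612.15559.
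- **[F]** M. Fischer, On the connection between symmetric $N$-player games and mean field games, arXiv:1405.1345.
- **[G]** P. J. Graber, A "trembling hand perfect" equilibrium for a certain class of mean field games, arXiv:2506.11868.
- **[HMC]** M. Huang, R. Malhamé, P. Caines, Large population stochastic dynamic games: closed-loop McKean–Vlasov systems and the Nash certainty equivalence principle, *Commun. Inf. Syst.* 6 (2006).
- **[K]** S. N. Kruzhkov, First order quasilinear equations in several independent variables, *Math. USSR-Sb.* 10 (1970).
- **[L1]** D. Lacker, A general characterization of the mean field limit for stochastic differential games, arXiv:1408.2708.
- **[L2]** D. Lacker, On the convergence of closed-loop Nash equilibria to the mean field game limit, arXiv:1808.02745.
- **[LL]** J.-M. Lasry, P.-L. Lions, Mean field games, *Jpn. J. Math.* 2 (2007).
- **[LLS]** J.-M. Lasry, P.-L. Lions, B. Seeger, Dimension reduction techniques in deterministic mean field games, arXiv preprint, May 2021.
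- **[MPY]** J. Ma, P. Protter, J. Yong, Solving forward-backward stochastic differential equations explicitly: a four step scheme, *Probab. Theory Related Fields* 98 (1994).
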